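\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\TT{\mathbb T}\def\CC{\mathbb C}\def\QQ{\mathbb Q}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cK{\mathcal K}\def\cS{\mathcal S}\def\cU{\mathcal U}
\def\eps{\varepsilon}
\def\wk{{\textstyle\bigwedge^k}}
\DeclareMathOperator{\diff}{Diff}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\im}{im}\DeclareMathOperator{\id}{id}

\begin{document}

\title{Entropy rigidity and simultaneous linearization for non-commuting random diffeomorphisms of tori}
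\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a random perturbation of a uniformly hyperbolic family of automorphisms of $\TT^d$, the sum of the positive Lyapunov exponents of the stationary SRB measure is at most its linear value. We determine, in every dimension, the families for which equality forces a simultaneous smooth conjugacy to affine maps. They are the families that are irreducible over $\QQ$ and have no common contracted or expanded subspace. When the linear part is Zariski dense, the result holds for $C^2$ maps with no smallness assumption. For irreducible families of positive matrices, hyperbolic or not, the top exponent alone is rigid. These results extend a theorem of Brown and Shi for perturbations on $\TT^2$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $f_1,\dots,f_m$ be $C^r$ diffeomorphisms of $\TT^d$, where $d\ge2$ and $2\le r\le\infty$, and let $A_1,\dots,A_m\in\GL(d,\ZZ)$ be their linear parts. Composing the $f_i$ independently and with equal probabilities gives a random walk on $\TT^d$. For an ergodic stationary measure $\mu$, write $\lambda(\mu)$ for the top Lyapunov exponent and $\Lambda(\mu)$ for the sum of the positive exponents, with multiplicity. If $\mu$ is SRB, then $\Lambda(\mu)$ is its fiber entropy. Write $\lambda_0$ and $\Lambda_0$ for the same quantities for the random product of the $A_i$.

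We call the family \emph{$C^{r-}$-linearizable} if there is $h\in\diff^{r-}(\TT^d)$ with
$$h\circ f_i\circ h^{-1}=A_i+v_i,\qquad v_i\in\TT^d,\quad i=1,\dots,m.$$
Here $C^{r-}$ means $C^r$ if $r$ is infinite or not an integer, and $C^{r-\delta}$ for all $\delta>0$ otherwise. This paper asks when one numerical equality, $\Lambda(\mu)=\Lambda_0$ or $\lambda(\mu)=\lambda_0$, implies linearizability.

Dolgopyat and Krikorian \cite{DK} deduced linearizability from Lyapunov exponents for random perturbations of rotations of spheres, and DeWitt \cite{DeW} treated isotropic manifolds. For one conservative perturbation of a generic Anosov automorphism, equality of all exponents gives a smooth conjugacy \cite{SY,GKS}. Brown and Shi proved the random version of that result, also for commuting generic linear parts, again using all exponents \cite[Theorems 1.3 and 3.7]{BS}. For non-commuting linear parts they found a stronger phenomenon: on $\TT^2$, near the linear model, the positive exponent suffices \cite[Theorems 1.5 and 3.10]{BS}. That is the closest earlier result. Its proof uses that the unstable leaves are curves, so that the Jacobian of the conjugacy along a leaf is its derivative.

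\subsection{Perturbations of hyperbolic families on $\TT^d$}

Let $\cA=\{A_i\}$ be a hyperbolic family (Definition \ref{def:hyp}), for instance one with common stable and unstable cones. Let $\Gamma$ be the group it generates, and let $L^s\oplus L^u$ be the hyperbolic splitting of $A_1$. Consider two conditions.
\begin{itemize}
\item[(I)] $\Gamma$ preserves no rational subspace other than $0$ and $\RR^d$.
\item[(S)] No nonzero $\Gamma$-invariant subspace of $\RR^d$ is contained in $L^s$ or in $L^u$.
\end{itemize}
Both hold if $\cA$ is \emph{irreducible}, meaning that $\Gamma$ preserves no real subspace other than $0$ and $\RR^d$. Our main result says that these conditions characterize rigidity.

\begin{Theorem}\label{thm:main}
Let $\cA\subset\GL(d,\ZZ)$ be a finite hyperbolic family.
\begin{enumerate}
\item Suppose {\rm(I)} and {\rm(S)} hold. There is $\ell$ such that, for $r\ge\ell$ and $f_i\in\diff^r(\TT^d)$ sufficiently $C^\ell$-close to $A_i$, we have $\Lambda(\mu_{\rm SRB})\le\Lambda_0$, with equality if and only if $\{f_i\}$ is $C^{r-}$-linearizable.
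\item Suppose {\rm(I)} or {\rm(S)} fails. Then the list $(A_1,A_1,A_2,\dots,A_m)$ has arbitrarily $C^\infty$-small perturbations with $\Lambda(\mu_{\rm SRB})=\Lambda_0$ that no homeomorphism conjugates to affine maps.
\end{enumerate}
\end{Theorem}

\begin{Remark}\
\begin{enumerate}
\item In part 1 nothing is assumed about individual exponents or about eigenvalue multiplicities, and no element of $\Gamma$ needs to have an irreducible characteristic polynomial.
\item For $d=2$ the two conditions say that the $A_i$ do not all commute, which is the hypothesis of \cite[Theorem 3.10]{BS}. Commuting families never satisfy (S).
\item Odd symmetric powers of non-commuting positive $2\times2$ matrices give irreducible examples. Matrices in $\SL(2,\ZZ[\sqrt2])$ with totally positive entries that generate a Zariski dense subgroup of $\SL(2,\RR)^2$ give examples on $\TT^4$ that satisfy (I) and (S) but are reducible over $\RR$.
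\end{enumerate}
\end{Remark}

\subsection{Global rigidity for Zariski dense families}

When $\Gamma$ is large, neither smallness nor high regularity is needed.

\begin{Theorem}\label{thm:global}
Let $r\ge2$. Suppose that $\{f_i\}\subset\diff^r(\TT^d)$ and $\{A_i\}$ are hyperbolic families and that the Zariski closure of $\Gamma$ contains $\SL(d,\RR)$. Then $\Lambda(\mu_{\rm SRB})\le\Lambda_0$, with equality if and only if $\{f_i\}$ is $C^{r-}$-linearizable.
\end{Theorem}

\begin{Remark}
On $\TT^2$ this removes the smallness assumption from the theorem of Brown and Shi. We do not know whether Theorem \ref{thm:global} holds under (I) and (S) alone. In that generality our proof is local, and $\ell$ is large and depends on $\cA$.
\end{Remark}

\subsection{Positive matrices on $\TT^d$}

A matrix with positive entries need not be hyperbolic when $d\ge3$. Perturbations of such matrices still have a one-dimensional strong unstable foliation, and stationary $u$-Gibbs measures along it. Every stationary SRB measure is one of these.

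\begin{Theorem}\label{thm:positive}
Let $\{A_i\}\subset\GL(d,\ZZ)$ be an irreducible family of positive matrices, and let $f_i\in\diff^r(\TT^d)$, $r\ge2$, be sufficiently $C^1$-close to $A_i$. Every ergodic stationary $u$-Gibbs measure $\mu$ satisfies $\lambda(\mu)\le\lambda_0$, with equality if and only if $\{f_i\}$ is $C^{r-}$-linearizable.
\end{Theorem}

The case $d=2$ is \cite[Theorem 1.5]{BS}.

We outline the proof of Theorem \ref{thm:main}. As in \cite{SY,BS}, equality makes the unstable Jacobian cohomologous to the linear one. For a single map near an automorphism this does not give a smooth conjugacy; see \cite{GRH}. Here we can vary the past and the future independently. Doing so produces a \emph{non-random} invariant subbundle of $\wk T\TT^d\oplus\wk\RR^d$, where $k$ is the unstable dimension. Conditions (I) and (S) imply that the infinitesimal stabilizer of its linear model contains no rank one matrix with rational kernel. The subbundle therefore detects every Fourier mode of the perturbation, and a KAM scheme removes these modes.

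\section{Preliminaries}

\subsection{Random walks and skew products}

Let $\nu$ be a probability on $\diff^r(\TT^d)$ with compact support $\cK$. The linear parts $A_f$, $f\in\cK$, form a finite set $\cA$ generating a group $\Gamma$. We lift each $f$ to $\RR^d$ with $f(0)\in[-\frac12,\frac12)^d$, and use $\nu$ and $\cK$ also for the lifted measure and its compact support.

Put $\Omega=\cK^\ZZ$ and $F(\omega,x)=(\sigma\omega,\omega_0(x))$. The fiber maps of $F^q$ are $f^q_\omega$, with linear parts $A^q_\omega$. The \emph{past} of $\omega$ is $(\omega_i)_{i<0}$ and its \emph{future} is $(\omega_i)_{i\ge0}$. A stationary measure $\mu$ corresponds to an $F$-invariant measure $\hat\mu$ over $\nu^\ZZ$, under which the future is independent of the pair formed by the past and $x$ \cite[Chapter I]{LQ}.

Covectors, including Fourier frequencies, are row vectors. We write $c\otimes n$ for the map $x\mapsto n(x)c$.

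\subsection{Hyperbolic families}

\begin{Definition}\label{def:hyp}
The family $\cK$ is \emph{hyperbolic} if there is a continuous $DF$-invariant splitting $E^s_\omega(x)\oplus E^u_\omega(x)$ over $\Omega\times\TT^d$, with $E^s$ uniformly contracted and $E^u$ uniformly expanded.
\end{Definition}

This property is $C^1$-open, and cone hyperbolic families have it \cite[Section 2.2]{BS}. The bundle $E^u_\omega$ depends only on the past, and $E^s_\omega$ only on the future. Both are tangent to foliations with uniformly $C^r$ leaves. Both are H\"older in $x$, with an exponent that is uniform on a $C^1$-neighborhood. If $\cA$ is hyperbolic, we write $L^s_\omega\oplus L^u_\omega$ for its splitting and put $k=\dim L^u_\omega$.

\begin{Lemma}\label{lem:franks}
If $\cK$ and $\cA$ are hyperbolic, there is a homeomorphism $H(\omega,x)=(\omega,H_\omega x)$ of $\Omega\times\TT^d$ with $H_{\sigma\omega}\circ f^1_\omega=A^1_\omega\circ H_\omega$.
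\end{Lemma}

\begin{proof}
Summing geometric series along $L^s_\omega$ and $L^u_\omega$ gives a unique solution on $\RR^d$ with $H_\omega-\id$ periodic and uniformly bounded. It is continuous in $(\omega,x)$. For periodic $\omega$ it is a homeomorphism by the Franks--Manning theorem \cite{Fr,Mn}. Periodic words are dense, so it suffices to show that their inverses $H_\omega^{-1}$ are equicontinuous.

For periodic $\omega$, a stable and an unstable leaf meet exactly once in $\RR^d$. By uniform local product structure, there is therefore $\delta>0$ such that two points of one unstable leaf at Euclidean distance less than $\delta$ have leaf distance at most $1$. The preimage under $H_\omega$ of a unit ball in a linear unstable leaf is connected and has bounded Euclidean diameter. Covering it by boundedly many balls of radius $\delta/2$ bounds its leaf diameter. Iterating backwards gives a uniform modulus of continuity for $H_\omega^{-1}$ along $L^u_\omega$. The same argument applies along $L^s_\omega$.
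\end{proof}

\subsection{Stationary $u$-Gibbs measures}\label{sec:gibbs}

Consider an $F$-invariant expanding foliation that is either the unstable foliation of a hyperbolic family or the strong unstable foliation in Theorem \ref{thm:positive}. Let $J(z)$ be the leafwise Jacobian of $F$ at $z=(\omega,x)$. Let $\rho_z$ be the measure on the leaf of $z$ with density
$$y\mapsto\prod_{q\ge1}\frac{J(F^{-q}z)}{J(F^{-q}y)}.$$
The logarithm of this density is uniformly $C^{r-1}$ on leaf balls of fixed radius about $z$. The measure $\rho_z$ is continuous in $z$, does not depend on the future, and satisfies $F_*\rho_z=J(z)^{-1}\rho_{Fz}$.

A stationary measure $\mu$ is \emph{$u$-Gibbs} if $\hat\mu$ has absolutely continuous conditional measures on these leaves. For a hyperbolic family we call it \emph{SRB}. Ergodic ones exist by the usual averaging construction \cite{PS}, \cite[Chapter VII]{LQ}. Uniqueness is not needed below.

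We use the following standard facts \cite{LS,LY}, \cite[Chapter VI]{LQ}. There is a measurable partition $\zeta$ such that, almost everywhere, $\zeta(z)$ is a bounded neighborhood of $z$ in its leaf and the sets $F^q\zeta(F^{-q}z)$ exhaust the leaf. The partitions $F^{-q}\zeta$ increase to the partition into points. If $\mu$ is $u$-Gibbs, the conditional measure of $\hat\mu$ on $\zeta(z)$ is the normalized restriction of $\rho_z$.

\section{General statements}

We now allow any compactly supported $\nu$. Linearizability refers to all $f\in\cK$, and $\Lambda_0(\nu)$, $\lambda_0(\nu)$ are computed from the law of $A_f$. Given disjoint neighborhoods $\cU_i$ of the distinct matrices $A_i$, we say that $\nu$ is \emph{carried by} $\{\cU_i\}$ if $\cK\subset\bigcup\cU_i$ and $\nu(\cU_i)>0$ for all $i$.

\begin{Theorem}\label{thm:A}
Let $\cA$ be a finite hyperbolic family satisfying {\rm(I)} and {\rm(S)}. There are an integer $\ell$ and $C^\ell$-neighborhoods $\cU_i$ of the $A_i$ with the following property. Let $r\ge\ell$, let $\nu$ on $\diff^r(\TT^d)$ be carried by $\{\cU_i\}$, and let $\mu$ be an ergodic stationary SRB measure. Then $\Lambda(\mu)\le\Lambda_0(\nu)$, with equality if and only if $\cK$ is $C^{r-}$-linearizable.
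\end{Theorem}

\begin{Theorem}\label{thm:B}
Let $r\ge2$. Suppose that $\cK\subset\diff^r(\TT^d)$ and $\cA$ are hyperbolic and that the Zariski closure of $\Gamma$ contains $\SL(d,\RR)$. Then every ergodic stationary SRB measure satisfies $\Lambda(\mu)\le\Lambda_0(\nu)$, with equality if and only if $\cK$ is $C^{r-}$-linearizable.
\end{Theorem}

\begin{Theorem}\label{thm:C}
Let $\cA$ be a finite irreducible family of positive matrices in $\GL(d,\ZZ)$. There are $C^1$-neighborhoods $\cU_i$ of the $A_i$ with the following property. Let $r\ge2$, let $\nu$ on $\diff^r(\TT^d)$ be carried by $\{\cU_i\}$, and let $\mu$ be an ergodic stationary $u$-Gibbs measure. Then $\lambda(\mu)\le\lambda_0(\nu)$, with equality if and only if $\cK$ is $C^{r-}$-linearizable.
\end{Theorem}

A $C^1$ conjugacy preserves exponents, so in each case linearizability implies equality. These three theorems contain the results of the introduction, apart from Theorem \ref{thm:main}(2), which is proved in Section \ref{sec:nec}.

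\section{Equality of exponents and a non-random subbundle}

\subsection{Comparison of leafwise measures}

The first lemma is the convexity argument of Ledrappier and Young \cite[Section 6.1]{LY}, used for rigidity in \cite{SY,BS}.

\begin{Lemma}\label{lem:jensen}
In the setting of Section \ref{sec:gibbs}, suppose that each leaf carries a Radon measure of full support, written $m_z$ for the leaf of $z$. Assume that $m_z$ is weakly continuous in $z$ and that $F_*m_z=J^0(\omega)^{-1}m_{Fz}$, with $J^0$ continuous and positive. Then every $u$-Gibbs measure satisfies
$$\int\log J\,d\hat\mu\le\int\log J^0\,d\nu^\ZZ.$$
The set of $z$ for which $m_z=\kappa(z)\rho_z$ for some constant $\kappa(z)$ is a closed union of leaves, on which $\kappa$ is continuous and positive. In case of equality this set contains $\supp\hat\mu$.
\end{Lemma}

\begin{proof}
The assertion about $\kappa$ follows from the continuity of $m_z$ and $\rho_z$. Put $b(z)=m_z(\zeta(z))/\rho_z(\zeta(z))$, and let $J_q$ and $J^0_q$ be the products of $J$ and $J^0$ over $q$ steps. By equivariance,
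$$Q_q(z):=\frac{m_z((F^{-q}\zeta)(z))\,/\,m_z(\zeta(z))}{\rho_z((F^{-q}\zeta)(z))\,/\,\rho_z(\zeta(z))}
=\frac{J_q(z)}{J^0_q(\omega)}\cdot\frac{b(F^qz)}{b(z)}.$$
Integrating on each atom of $\zeta$ gives $\int Q_q\,d\hat\mu\le1$. So the coboundary $\log b\circ F^q-\log b$ has integrable positive part, and hence has integral zero. Jensen's inequality gives
$$q\int\log(J/J^0)\,d\hat\mu=\int\log Q_q\,d\hat\mu\le0.$$
If equality holds, then $Q_q=1$ almost everywhere for all $q$. The normalized restrictions of $m_z$ and $\rho_z$ to $\zeta(z)$ then agree on every $F^{-q}\zeta$, so they coincide. Applying this at $F^{-q}z$ and pushing forward gives proportionality on almost every leaf.
\end{proof}

\subsection{Construction of the subbundle}

Assume that $\cK$ and $\cA$ are hyperbolic. Let $m_z$ be the pullback by $H_\omega$ of Lebesgue measure on the linear unstable leaf, and let $J^0$ be the Jacobian of $A^1_\omega$ on $L^u_\omega$. Lemma \ref{lem:jensen} gives $\Lambda(\mu)\le\Lambda_0(\nu)$.

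Let $\pi_\omega(x)$ be the projection onto $E^u_\omega(x)$ along $E^s_\omega(x)$, and let $\pi^0_\omega$ be its linear counterpart. Put
$$\cE=\wk\RR^d\oplus\wk\RR^d,\qquad \cD_f(x)=\wk D_xf\oplus\wk A_f,\qquad \Pi_\omega(x)=\wk\pi_\omega(x)\oplus\wk\pi^0_\omega.$$
Thus $\Pi_\omega(x)$ is an equivariant projection of rank two.

\begin{Proposition}\label{prop:R}
Suppose $\Lambda(\mu)=\Lambda_0(\nu)$. There are isomorphisms $\Theta_\omega(x):\wk L^u_\omega\to\wk E^u_\omega(x)$, continuous in $(\omega,x)$ and H\"older in $x$ with the same exponent as $E^u$, such that the spaces
$$G_\omega(x)=\{(\Theta_\omega(x)v,v):v\in\wk L^u_\omega\},\qquad R_x=\sum_{\omega\in\Omega}G_\omega(x)\subset\cE$$
satisfy
\begin{enumerate}
\item $\cD_f(x)R_x\subset R_{f(x)}$ for all $f\in\cK$ and all $x$;
\item $\Pi_\omega(x)R_x=G_\omega(x)$ for all $\omega$ and $x$.
\end{enumerate}
These properties persist if $\Theta$ is multiplied by a nonzero constant.
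\end{Proposition}

\begin{proof}
Every $L^u_\omega$ is dense in $\TT^d$. Otherwise a nonzero integer covector $n$ would annihilate it, and the nonzero integer covectors $nA^q_{\sigma^{-q}\omega}$ would tend to zero. By Lemma \ref{lem:jensen}, $H_*\hat\mu$ has Lebesgue conditional measures along $L^u_\omega$. Its fiber measures are thus invariant under a dense group of translations, and so they are Lebesgue measure. Hence $\hat\mu$ has full support, and $\kappa$ is defined and continuous everywhere. Equivariance of $m$ and $\rho$ gives
\begin{equation}\label{eq:coh}
\kappa(Fz)J(z)=J^0(\omega)\kappa(z).
\end{equation}
Summing the logarithm of \eqref{eq:coh} along pairs of asymptotic orbits shows that $\kappa$ is H\"older along stable and unstable leaves, hence in $x$, with the exponent of $J$.

Let $\Theta_\omega(x)$ be the isomorphism of norm $1/\kappa(\omega,x)$ that acts on orientations as $H_\omega^{-1}$ does. By \eqref{eq:coh}, the lines $G_\omega(x)$ are equivariant. If $\omega$ and $\omega'$ have the same past, then $\Theta_{\omega'}(x)=t\,\Theta_\omega(x)$ for some $t$, and the same $t$ occurs at all backward iterates. Since $\sigma^{-q}\omega$ and $\sigma^{-q}\omega'$ approach each other, uniform continuity forces $t=1$. So $G_\omega(x)$ does not depend on the future. Choosing a future that begins with $f$ proves (1).

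For (2), let $w\in G_{\omega'}(x)$. We may assume that $\omega'$ and $\omega$ have the same future. Let $x_q$ and $w_q$ be the forward iterates of $x$ and $w$. Then $w_q\in G_{\sigma^q\omega'}(x_q)$, and $|w_q|=O(\|\wk A^q_\omega\|)=O(J^0_q(\omega))$. By uniform continuity,
$$\dist\big(\Pi_{\sigma^q\omega}(x_q)w_q,\;G_{\sigma^q\omega}(x_q)\big)=o\big(J^0_q(\omega)\big).$$
By \eqref{eq:coh}, the $q$-th iterate of the cocycle multiplies all lengths in the plane $\im\Pi_\omega(x)$ by $J^0_q(\omega)$, up to a bounded factor. Therefore $\Pi_\omega(x)w\in G_\omega(x)$.
\end{proof}

\section{The irreducibility conditions}

In this section $\cA$ is hyperbolic, $A=A_1$, and $\pi^s,\pi^u$ are the projections of $L^s\oplus L^u$. If $M$ is a product of elements of $\cA$, words with periodic past and periodic future show that $L^u_M\cap L^s=0=L^u\cap L^s_M$. Hence, for a subspace $V$ invariant under powers of $A$ and of $M$,
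\begin{equation}\label{eq:trans}
V\subset L^s\iff V\subset L^s_M,\qquad V\subset L^u\iff V\subset L^u_M.
\end{equation}

\subsection{Necessity}\label{sec:nec}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
We use the list $(A\circ g,A_1,\dots,A_m)$, where $g(x)=x+t\sin(2\pi n(x))\,c$. Here $t\neq0$ is small, $n$ is a nonzero integer covector, and $c\ne0$ lies in a $\Gamma$-invariant subspace $V$. The derivative cocycle preserves $V$ and agrees with the linear one on $\RR^d/V$. So $\Lambda=\Lambda_0$ provided the positive exponents in $V$ have the same sum as in the linear case.

If (I) fails, take $V$ proper and rational, and $n|_V=0$. Then the two cocycles agree on $V$.

Suppose that (I) holds and (S) fails. If $V\subset L^s$, then $V\subset L^s_\omega$ for all $\omega$, by \eqref{eq:trans} and continuity. Both cocycles then contract $V$, for any $n$ and $c$. If $V\subset L^u$ and $\dim V\ge2$, take $n(c)=0$. Both cocycles then expand $V$, with the same determinant. If $V$ is a line, the commutator subgroup of $\Gamma$ fixes it pointwise. The fixed space of that subgroup is rational and invariant, so $\Gamma$ is abelian and we may use $V=L^s$ instead.

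If $A$ and $A\circ g$ were simultaneously conjugate to affine maps, then $g$ would be conjugate to a translation. But $g$ has a fixed point and is not the identity.
\end{proof}

\subsection{Rank one matrices and a Diophantine estimate}

From now until the end of Section \ref{sec:kam}, assume (I) and (S). By (I), $\Gamma$ acts semisimply on $\RR^d$. By Chevalley's theorem it also acts semisimply on $\cE$, where the action is diagonal. Let $\Gamma^0$ be the intersection of $\Gamma$ with the identity component of its Zariski closure. This is a normal subgroup of finite index. It acts semisimply, and it is irreducible in the Zariski topology.

\begin{Lemma}\label{lem:span}
Every $\Gamma^0$-invariant subspace $V\subset\RR^d$ is spanned by $\Gamma^0\pi^sV$, and also by $\Gamma^0\pi^uV$. In particular the spaces $gL^s$, $g\in\Gamma^0$, span $\RR^d$ and have zero intersection, and the same holds for the spaces $gL^u$.
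\end{Lemma}

\begin{proof}
A power of $A$ lies in $\Gamma^0$, so $\pi^s$ and $\pi^u$ preserve $V$. By semisimplicity it suffices to exclude a nonzero $V$ contained in $L^s$ or in $L^u$. Suppose $V\subset L^s$. Each coset of $\Gamma^0$ contains a product $M$ of elements of $\cA$. By \eqref{eq:trans}, $V\subset L^s_M$, so $MV\subset L^s_M$. Since $MV$ is $\Gamma^0$-invariant, \eqref{eq:trans} gives $MV\subset L^s$. Thus $\Gamma V\subset L^s$, contrary to (S). The case of $L^u$ is the same.
\end{proof}

Write $\wk\pi^u=v_0\otimes\alpha_0$, so that $\alpha_0(v_0)=1$. Let $\cS$ be the set of $\Gamma$-invariant subspaces $R\subset\cE$ such that, for some $t\in[\frac12,2]$,
$$(tv_0,v_0)\in R\subset\{(w,v):\alpha_0(w)=t\alpha_0(v)\}.$$
This set is compact and semialgebraic. For a $d\times d$ matrix $T$, let $\dot T$ be its action on $\wk\RR^d$ as a derivation. Let $p_R(T):R\to\cE/R$ be the map induced by $\dot T\oplus0$.

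\begin{Proposition}\label{prop:dioph}
There are $C,\tau>0$ such that
$$\|p_R(c\otimes n)\|\ge C^{-1}|n|^{-\tau}|c|\qquad\text{for all }R\in\cS,\ n\in\ZZ^d\setminus\{0\},\ c\in\CC^d.$$
\end{Proposition}

\begin{proof}
It suffices to treat real $c$. The kernel $\mathfrak p$ of $p_R$ is a Lie algebra normalized by $\Gamma$. For $T_1,T_2\in\mathfrak p$, the vectors $(\dot T_2v_0,0)$ and $(\dot T_1\dot T_2v_0,0)$ lie in $R$. So $\alpha_0$ vanishes on their first components. Expanding in a basis adapted to $L^u\oplus L^s$ gives
$$\alpha_0(\dot T_2v_0)=\tr(\pi^uT_2),\qquad
\alpha_0(\dot T_1\dot T_2v_0)=\tr(\pi^uT_1)\tr(\pi^uT_2)+\tr(\pi^uT_1\pi^sT_2).$$
Hence $\tr(\pi^uT_1\pi^sT_2)=0$ for all $T_1,T_2\in\mathfrak p$.

Suppose $T_i=c_i\otimes n_i\in\mathfrak p$, with $c_i$ and $n_i$ real. Conjugating $T_1$ and $T_2$ independently, we obtain
$$n_1(g_1^{-1}\pi^sg_2c_2)\cdot n_2(g_2^{-1}\pi^ug_1c_1)=0\qquad\text{for all }g_1,g_2\in\Gamma^0.$$
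One of the two factors vanishes identically, since $\Gamma^0\times\Gamma^0$ is Zariski irreducible. Apply Lemma \ref{lem:span} to the span of $\Gamma^0c_2$ or of $\Gamma^0c_1$. It gives $n_1(c_2)=0$ or $n_2(c_1)=0$, that is, $T_1T_2=0$ or $T_2T_1=0$.

Consequently $T_1T_2$ equals $0$ or $[T_1,T_2]$, and so lies in $\mathfrak p$. Also $T_1^2=0$. The elements of $\mathfrak p$ of rank at most one therefore form a semigroup of nilpotent matrices. By Levitzki's theorem, such a semigroup has a nonzero common kernel. This kernel is $\Gamma$-invariant. We conclude that if $c\ne0$ and $p_R(c\otimes n)=0$, then $n$ annihilates a nonzero $\Gamma$-invariant subspace.

Choose $\gamma_1,\dots,\gamma_q\in\Gamma$ spanning the linear span of $\Gamma$, and put
$$\Delta(n)=\det\sum_j(n\gamma_j)^T(n\gamma_j).$$
This is a homogeneous integer polynomial of degree $2d$. It vanishes exactly when $n$ annihilates a nonzero invariant subspace. For integer $n\ne0$, the annihilator of $n\Gamma$ is rational, invariant and proper, so (I) gives $\Delta(n)\ge1$.

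\L ojasiewicz's inequality \cite[Corollary 2.6.7]{BCR} states that if $\phi,\psi$ are continuous semialgebraic functions on a compact semialgebraic set and $\phi^{-1}(0)\subset\psi^{-1}(0)$, then $|\psi|^a\le C|\phi|$ for some $a$ and $C$. Thus $\Delta(n)^a\le C\|p_R(c\otimes n)\|$ for $R\in\cS$ and $|c|=|n|=1$. The proposition follows by homogeneity.
\end{proof}

\subsection{Regularity of a simultaneous conjugacy}

The next lemma reduces Theorems \ref{thm:A} and \ref{thm:B} to finding a $C^1$ conjugacy. Its proof is a finite-regularity form of the wave front set argument of \cite{RT,FKS}. See \cite{GHS} for related results on Zariski dense groups.

\begin{Lemma}\label{lem:reg}
If a $C^1$ diffeomorphism $h$ conjugates every $f\in\cK\subset\diff^r(\TT^d)$ to an affine map with linear part $A_f$, then $h$ is $C^{r-}$.
\end{Lemma}

\begin{proof}
We may assume $r<\infty$. For $g\in\Gamma^0$, let $W_g$ be the preimage under $h$ of the linear foliation parallel to $gL^s$. It is the stable foliation of a $C^r$ Anosov diffeomorphism in the group generated by $\cK$.

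Fix $x_0$ and a real covector $n\ne0$. For any vector $c\neq0$, Lemma \ref{lem:span} shows that $n|_{T_{x_0}W_g}\ne0$ and $c\notin gL^s$ are nonempty Zariski open conditions on $g\in\Gamma^0$. So they can be met together. Each coordinate of $h$ is therefore a finite sum of $C^1$ functions $u$, each constant on the leaves of some $W_g$ with $n|_{T_{x_0}W_g}\ne0$.

Let $K$ be a Schwartz function whose Fourier transform is supported in a small ball about $n$, and put $K_\tau(x)=\tau^{-d}K(x/\tau)$. Let $\chi$ be a cutoff supported near $x_0$. We claim that
\begin{equation}\label{eq:LP}
\|K_\tau*(\chi u)\|_\infty=O(\tau^r)\qquad\text{as }\tau\to0.
\end{equation}
Finitely many such balls cover the annulus $\frac12\le|n|\le2$. So \eqref{eq:LP} and the Littlewood--Paley characterization of H\"older--Zygmund spaces give the lemma.

In linear coordinates $(y,z)$ near $x_0$, the leaves of $W_g$ are uniformly $C^r$ graphs $z=\psi_t(y)$, and $u$ takes a value $u_t$ on each. Lebesgue measure is $\varrho_t(y)\,dy\,dt$, where $\varrho_t(y)$ is the Jacobian of the holonomy $t\mapsto\psi_t(y)$. By the product formula for this Jacobian, $\log\varrho_t$ is uniformly $C^{r-1}$ in $y$; see \cite{LMM}. Extend the $\psi_t$ to all $y$ with uniform bounds.

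Points $x$ outside the chart contribute $O(\tau^a)$ for every $a$, and so does the term $u(x)(K_\tau*\chi)(x)$. For $x=(y,z)$ in the chart, put $b_t=(z-\psi_t(y))/\tau$. Then
$$K_\tau*\big(\chi\,(u-u(x))\big)(x)=\tau^{-k}\int(u_t-u(x))\,I_t(b_t,\tau)\,dt,$$
where, writing $\chi_t(y)=\chi(y,\psi_t(y))$,
$$I_t(b,\tau)=\int K\Big(-w,\;b-\frac{\psi_t(y+\tau w)-\psi_t(y)}{\tau}\Big)(\chi_t\varrho_t)(y+\tau w)\,dw.$$

For fixed $b$, this is a $C^{r-1}$ function of $\tau\in[0,1]$, with norm $O((1+|b|)^{-a})$ for every $a$. Its value and derivatives at $\tau=0$ are integrals, over an affine plane parallel to a tangent plane of $W_g$, of derivatives of $K$ multiplied by polynomials. They vanish, because the support of $\hat K$ misses the annihilator of that plane. Hence $|I_t(b,\tau)|\le C_a\tau^{r-1}(1+|b|)^{-a}$. Finally, $|u_t-u(x)|\le C\tau|b_t|$, and $\tau^{-k}dt$ is comparable to $db_t$. This proves \eqref{eq:LP}.
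\end{proof}

\section{Simultaneous linearization near hyperbolic families}\label{sec:kam}

Write each $f$ as $f=a_f\circ(\id+X_f)$, where $a_f=A_f+v_f$ is affine and $X_f:\TT^d\to\RR^d$ has mean zero. Throughout this section, the set of linear parts of $\cK$ is the fixed family $\cA$, and $\Lambda(\mu)=\Lambda_0(\nu)$.

\subsection{The subbundle is almost constant}

The dimension of $R_x$ is lower semicontinuous. Let $U$ be the open set where it is maximal. On $U$ the field $R$ is locally H\"older, but we have no a priori bound on its H\"older constant. The next lemma supplies one. It uses holonomies of the individual Lyapunov blocks, a device taken from \cite{Sa,KS}.

\begin{Lemma}\label{lem:holder}
There are $\theta\in(0,1)$ and $C,\eps_0>0$, depending only on $\cA$, with the following property. Suppose $\|X_f\|_{C^2}\le\eps\le\eps_0$ for all $f\in\cK$. Then $U$ is dense, and $R|_U$ extends to a subbundle $\bar R$ over $\TT^d$ that is invariant under every $\cD_f$ and satisfies
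$$\dist(\bar R_x,\bar R_y)\le C\eps\,d(x,y)^\theta.$$
\end{Lemma}

\begin{proof}
By Proposition \ref{prop:R}(1), every $f\in\cK$ maps $U$ into $U$, and $\cD_f(x)R_x=R_{f(x)}$ on $U$. Fix $f\in\cK$ with $A_f=A$. It is a transitive Anosov diffeomorphism, so $U$ is dense. It suffices to prove the estimate for nearby $f$-periodic points of $U$.

Let $B$ be the action of $A$ on $\cE$, and split $\cE=\bigoplus\cE_j$ according to the moduli of its eigenvalues. Choose $\theta$ smaller than the H\"older exponent in Proposition \ref{prop:R}. Require also that $(2\max\|A^{\pm1}\|)^\theta$ be smaller than every ratio greater than $1$ of two such moduli. By a Neumann series, $Z\mapsto BZ-(Z\circ f)B$ then has a uniformly bounded inverse on block off-diagonal $C^\theta$ functions.

Since $\|\cD_f-B\|_{C^\theta}=O(\eps)$, the contraction principle gives an off-diagonal $Z$ with $\|Z\|_{C^\theta}=O(\eps)$ and
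$$\cD_f\,(I+Z)=(I+Z\circ f)\,\cD',$$
where $\cD'=\bigoplus\cD_j$ is the block diagonal part of $\cD_f(I+Z)$. The field $R'=(I+Z)^{-1}R$ is $\cD'$-invariant on $U$. At a periodic point the blocks of the return map have disjoint spectra, so $R'=\bigoplus(R'\cap\cE_j)$ there. By continuity this holds on all of $U$.

For small $\eps$, each $\cD_j$ has arbitrarily small exponential distortion. For $z\in W^s_{\rm loc}(x)$, a telescoping sum shows that $\lim_q\cD_j^q(z)^{-1}\cD_j^q(x)$ exists and is within $C\eps\,d(x,z)^\theta$ of the identity. Suppose that $x\in U$ is periodic and $z\in U$. Then this limit maps $R'_x\cap\cE_j$ to $R'_z\cap\cE_j$. Indeed, $R'$ is $\theta$-H\"older near the finite orbit of $x$, so the distance between the two iterated subspaces decays faster than the distortion grows. The same holds along unstable leaves.

Now let $x,y\in U$ be nearby periodic points, and let $z\in W^s_{\rm loc}(x)\cap W^u_{\rm loc}(y)$. The backward orbit of $z$ approaches the orbit of $y$, so the whole orbit of $z$ lies in $U$. Comparing both $R'_x$ and $R'_y$ with $R'_z$ gives the estimate.
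\end{proof}

\subsection{The inductive step}

Call $\cK$ \emph{$\eps$-good} if $\|X_f\|_{C^2}\le\eps$ and $\|X_f\|_{C^\ell}\le\eps^{-1}$ for all $f\in\cK$. We follow the general pattern of the KAM schemes in \cite{DK,DaK}, and sum along orbits of frequencies as in \cite{DaK}.

\begin{Proposition}\label{prop:step}
There are $\ell$ and $\eps_1>0$, depending only on $\cA$, with the following property. If $\cK$ is $\eps$-good and $\eps\le\eps_1$, there is a $C^\infty$ diffeomorphism $g$ with $\|g-\id\|_{C^3}\le\eps^{1/2}$ such that $g^{-1}\cK g$ is $\eps^{1+\theta/2}$-good.
\end{Proposition}

\begin{proof}
Let $\ell>d+4$, and put
$$\eta=\eps^{1+\theta},\qquad N=\eps^{-(2+\theta)/\ell},\qquad\text{so that}\qquad\eps^{-1}N^{-\ell}=\eta.$$
Constants in $\lesssim$ and $O(\cdot)$ depend only on $\cA$ and $\ell$. We write $a\prec b$ if $a\lesssim N^Cb$ with $C$ \emph{independent of $\ell$}. Note that $\log(1/\eps)\prec1$.

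\medskip
\noindent\emph{Step 1: the linearized equation.}
Fix $x_0\in U$ and a constant word $\omega$ with linear part $A$. Rescale $\Theta$ so that $\alpha_0(\Theta_\omega(x_0)v_0)=1$. Then $G_\omega(x_0)$ is close to $\RR(v_0,v_0)$. By Lemma \ref{lem:holder}, each $A_i$ moves $R_{x_0}$ by $O(\eps)$.

The $\Gamma$-invariant subspaces of $\cE$ form a compact set. Each has an invariant complement, and $\Gamma$ acts linearly in the corresponding chart of graphs. In such a chart, the distance to the fixed set is at most a constant times the displacement under the generators. Using finitely many charts, we find a $\Gamma$-invariant splitting $\cE=R^0\oplus R^1$, with angle bounded below, such that $\dist(R^0,R_{x_0})\lesssim\eps$.

The projection $\wk\pi^u\oplus\wk\pi^u$ is a spectral projection of $A$ on $\cE$, so it preserves $R^0$. It is also close to $\Pi_\omega(x_0)$. By Proposition \ref{prop:R}(2), it maps $R^0$ onto a line close to $\RR(v_0,v_0)$. Hence $R^0\in\cS$.

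Write $\bar R_x$ as the graph of $S(x)\in\operatorname{Hom}(R^0,R^1)\subset\operatorname{End}(\cE)$. Then $\|S\|_{C^\theta}\lesssim\eps$. Identify $\cE/R^0$ with $R^1$ and put $p=p_{R^0}$.

Let $f$ be a composition of boundedly many elements of $\cK^{\pm1}$, and let $B$ be the action of $A_f$ on $\cE$. The usual tame estimates for compositions and inverses give $\|X_f\|_{C^2}\lesssim\eps$ and $\|X_f\|_{C^\ell}\lesssim\eps^{-1}$. Invariance of $\bar R$ gives
$$B^{-1}S(f(x))B=S(x)+p(D_xX_f)+O(\eps^2).$$
Replacing $f(x)$ by $a_f(x)$ costs $O(\eta)$. Put $p_nc=2\pi i\,p(c\otimes n)$. Taking Fourier coefficients, we get, for all $n\ne0$,
\begin{equation}\label{eq:fourier}
e^{2\pi i\,n(v_f)}B^{-1}\hat S(n)B-\hat S(nA_f)=p_{nA_f}\hat X_f(nA_f)+O(\eta).
\end{equation}
We also have the exact relation
\begin{equation}\label{eq:equiv}
B^{-1}(p_nc)B=p_{nA_f}(A_f^{-1}c).
\end{equation}

\medskip
\noindent\emph{Step 2: decay of $\hat S$.} We claim that
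\begin{equation}\label{eq:decay}
|\hat S(n)|\prec\eps^{-1}|n|^{1-\ell}+\eta\qquad(n\ne0).
\end{equation}
By Lemma \ref{lem:span} and Zariski irreducibility, each nonzero real covector is nonzero on both $gL^s$ and $gL^u$ for some $g\in\Gamma^0$. By compactness of the unit sphere, there are $\beta>1$ and finitely many conjugates of $A$ in $\Gamma$ such that, for each $n\ne0$, one of them, $\gamma$, satisfies
$$|n\gamma^j|\gtrsim\beta^{|j|}|n|\qquad\text{for all }j\in\ZZ.$$

Apply \eqref{eq:fourier} along this orbit, with a composition $f$ whose linear part is $\gamma$. Every right-hand side is $O(\eps^{-1}|n|^{1-\ell}+\eta)$. For $q=\lceil\log_\beta(1/\eps)\rceil$, the H\"older bound on $S$ gives
$$|\hat S(n\gamma^{\pm q})|\lesssim\eps\beta^{-\theta q}\le\eta.$$
Split $\operatorname{End}(\cE)$ into the parts where $S\mapsto B^{-1}SB$ has eigenvalues of modulus at least $1$ and less than $1$. Express the first component of $\hat S(n)$ through $\hat S(n\gamma^q)$, and the second through $\hat S(n\gamma^{-q})$. All operator powers that occur are bounded by a fixed polynomial in $q$. Since $q\prec1$, this proves \eqref{eq:decay}. In particular $|\hat S(n)|\prec\eta$ for $|n|\ge N$.

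\medskip
\noindent\emph{Step 3: the change of coordinates.}
By \eqref{eq:fourier} and \eqref{eq:equiv},
$$\dist(\hat S(n),\im p_n)\le C_0\dist(\hat S(n\gamma),\im p_{n\gamma})+O(\eta),$$
where $C_0$ depends only on $\cA$. The orbit $n\gamma^j$ leaves the ball of radius $N$ within $\log_\beta N+O(1)$ steps. Hence $\dist(\hat S(n),\im p_n)\prec\eta$.

For $0<|n|\le N$, define $\hat Y(n)$ by requiring $p_n\hat Y(n)$ to be the orthogonal projection of $\hat S(n)$ onto $\im p_n$. Put $\hat Y(n)=0$ otherwise. Then $Y$ is a real trigonometric polynomial, and
\begin{equation}\label{eq:approx}
|p_n\hat Y(n)-\hat S(n)|\prec\eta\qquad\text{for all }n\ne0.
\end{equation}
Proposition \ref{prop:dioph} gives $|\hat Y(n)|\prec|\hat S(n)|$. Together with $|\hat S(n)|\lesssim\eps$ and \eqref{eq:decay}, this yields
$$\|Y\|_{C^3}\prec\eps,\qquad\|Y\|_{C^\ell}\prec\eps^{-1}+N^\ell\eta=2\eps^{-1}.$$

For $f\in\cK$ put $Z_f=X_f+Y-A_f^{-1}Y\circ a_f$. By \eqref{eq:fourier}, \eqref{eq:equiv} and \eqref{eq:approx}, we have $|p_n\hat Z_f(n)|\prec\eta$. So Proposition \ref{prop:dioph} gives $|\hat Z_f(n)|\prec\eta$ for $0<|n|\le\|A_f\|N$. For all other $n$ we have $\hat Z_f(n)=\hat X_f(n)$. Summing the Fourier series,
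$$\|Z_f\|_{C^2}\prec\eta+\eps^{-1}N^{d+2-\ell}\prec\eta.$$
Splitting the series of $X_f$ at frequency $N$ similarly gives $\|X_f\|_{C^3}\prec\eps$.

\medskip
\noindent\emph{Step 4: the new error.}
Let $g=\id+Y$. For $\ell$ large and $\eps$ small it is a diffeomorphism. The standard composition estimates give $g^{-1}fg=a_f\circ(\id+Z_f+Q_f)$, with
\begin{gather*}
\|Q_f\|_{C^2}\lesssim(\|X_f\|_{C^3}+\|Y\|_{C^3})^2\prec\eta,\\
\|Z_f+Q_f\|_{C^\ell}\lesssim1+\|X_f\|_{C^\ell}+\|Y\|_{C^\ell}\prec\eps^{-1}.
\end{gather*}
Absorb the mean of $Q_f$ into $a_f$. Choose $\ell$ so large that every factor $N^C$ above is at most $\eps^{-\theta/4}$. Then choose $\eps_1$ so small that every implied constant is at most $\eps^{-\theta/4}$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose the $\cU_i$ so that $\cK$ is $\eps_1$-good, and assume equality. Equality is preserved by smooth conjugation. So Proposition \ref{prop:step} applies repeatedly, with $\eps_{j+1}=\eps_j^{1+\theta/2}$, and gives diffeomorphisms $g_j$. If $\eps_1$ is small, so is $\sum\eps_j^{1/2}$, and $g_1\circ\dots\circ g_j$ converges in $C^1$ to a diffeomorphism $h^{-1}$. Each $hfh^{-1}$ has constant derivative $A_f$, so it is affine. By Lemma \ref{lem:reg}, $h$ is $C^{r-}$.
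\end{proof}

\section{Simultaneous linearization of Zariski dense families}

We use two classical results.
\begin{itemize}
\item A linear automorphism of $\wk\RR^d$ that preserves the set of decomposable vectors has the form $\pm\wk P$, possibly composed with the Hodge star when $d=2k$ \cite{Ch}.
\item A Zariski dense subsemigroup of $\SL(d,\RR)$ contains a matrix whose eigenvalues have distinct moduli \cite{GM,BL}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Assume equality.

\medskip
\noindent\emph{Step 1: the derivative cocycle is conjugate to a constant one.}
The group $\Gamma$ acts irreducibly on $\wk\RR^d$. So the lines $\wk L^u_\omega$ span this space, and the kernels of the $\wk\pi^0_\omega$ have zero intersection. The first fact shows that $R_x$ projects onto the second factor of $\cE$. The second, with Proposition \ref{prop:R}(2), shows that $R_x$ contains no nonzero vector $(0,v)$. Hence $R_x=\{(\Phi_xv,v)\}$, where $\Phi_x$ is invertible and continuous in $x$, and
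$$\wk D_xf\circ\Phi_x=\Phi_{f(x)}\circ\wk A_f\qquad(f\in\cK).$$

The spaces $L^u_\omega$ are Zariski dense in the Grassmannian, and $\Phi_x$ maps $\wk L^u_\omega$ to $\wk E^u_\omega(x)$. So $\Phi_x$ preserves the decomposable vectors. Lifting to $\RR^d$, we can write $\Phi_x=(\wk C_x)\Phi_0$, where $C:\RR^d\to\GL(d,\RR)$ is continuous and $\ZZ^d$-periodic up to sign.

The matrix $B_f=C_{f(x)}^{-1}\,D_xf\,C_x$ satisfies $\wk B_f=\Phi_0(\wk A_f)\Phi_0^{-1}$, so it does not depend on $x$. Moreover, for a fixed $P$, either $B_f=\pm PA_fP^{-1}$ for all $f$, or $B_f=\pm P(A_f^T)^{-1}P^{-1}$ for all $f$. In particular the $B_f$ act irreducibly and have determinant $\pm1$.

\medskip
\noindent\emph{Step 2: the coframe $C_x^{-1}$ is exact.}
Choose a composition $g$ of elements of $\cK$ such that the eigenvalues of $A_g$ have distinct moduli. Replacing $g$ by $g^{-1}$ if necessary, we may assume that the spectral radius of $B_g$ is at most that of $A_g$. Let $\beta$ be the eigenvalue of $A_g$ of largest modulus, and let $nA_g=\beta n$ with $n\neq0$. The uniform limit
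$$\varphi=\lim_{q\to\infty}\beta^{-q}\,n\circ g^q$$
differs from $n$ by a periodic function and satisfies $\varphi\circ g=\beta\varphi$. It is Lipschitz, because $\|Dg^q\|=O(|\beta|^q)$.

The covector $b(x)=d\varphi_x\,C_x$ is bounded, measurable and $2\ZZ^d$-periodic. It satisfies $b(g(x))B_g=\beta\,b(x)$ almost everywhere. Boundedness kills its components along eigenvalues of $B_g$ of modulus less than $|\beta|$. So $b\circ g^2=b$. On $\RR^d/2\ZZ^d$, the map $g^2$ is a $C^2$ Anosov diffeomorphism preserving the measure $|\det C_x|^{-1}dx$, and is therefore ergodic. Thus $b$ is a nonzero constant.

Consider the space of constant covectors $b$ for which $bC_x^{-1}$ is the differential of a $C^1$ function on $\RR^d$. We have just seen that it is nonzero. It is invariant under every $B_f$, so it contains all covectors. Hence $C_x^{-1}=D_xh$ for a $C^1$ map $h$. Since $C$ is bounded, $h$ is a diffeomorphism of $\RR^d$.

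The map $h$ conjugates every $f\in\cK$ to an affine map. It conjugates each nontrivial deck translation to an affine map with linear part $\pm I$ and no fixed point, that is, to a translation. After composing with a linear map, $h$ therefore descends to a diffeomorphism of $\TT^d$ homotopic to the identity. Lemma \ref{lem:reg} completes the proof.
\end{proof}

\section{Simultaneous linearization near positive matrices}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\cC$ be the closed positive orthant. For small $\cU_i$, all entries of all $D_xf$ exceed $3/4$. These matrices contract $\cC$ projectively and expand the $\ell^1$-norm on it. This gives the strong unstable lines $E^u_\omega(x)$, which carry the top exponent, and their linear counterparts $L^u_\omega$.

\medskip
\noindent\emph{Step 1: the inequality.}
As $q\to\infty$, the normalized rows of $A^q_\omega$ converge to a uniformly positive unit covector $n_\omega$. It satisfies $n_{\sigma\omega}A^1_\omega=J^0(\omega)n_\omega$, where $J^0$ is continuous and $\int\log J^0\,d\nu^\ZZ=\lambda_0(\nu)$. The uniform limit
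$$\varphi_\omega=\lim_{q\to\infty}J^0_q(\omega)^{-1}\,n_{\sigma^q\omega}\circ f^q_\omega$$
depends only on the future. The function $\varphi_\omega-n_\omega$ is periodic and uniformly bounded, and
\begin{equation}\label{eq:phi}
\varphi_{\sigma\omega}\circ f^1_\omega=J^0(\omega)\,\varphi_\omega.
\end{equation}
If $y-x\in\cC\setminus\{0\}$, then $f^q_\omega y-f^q_\omega x$ tends to infinity in $\cC$, so $\varphi_\omega(y)>\varphi_\omega(x)$. Lemma \ref{lem:jensen} therefore applies to the Stieltjes measures $m_z=d\varphi_\omega$ on the leaves. It gives $\lambda(\mu)\le\lambda_0(\nu)$.

\medskip
\noindent\emph{Step 2: a candidate conjugacy.}
By irreducibility, the covectors $n_\xi$ span the dual space and the lines $L^u_\xi$ span $\RR^d$, as $\xi$ ranges over $\cA^\ZZ$. Choosing pasts and futures separately, fix $\xi^1,\dots,\xi^d\in\cA^\ZZ$ such that the $n_{\xi^i}$ are independent and the $L^u_{\xi^i}$ are independent. Choose $\omega^i\in\Omega$ with linear part $\xi^i$. For small $\cU_i$, the lines $E^u_{\omega^i}(x)$ are independent at every $x$. Define $h$ by
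$$n_{\xi^i}\circ h=\varphi_{\omega^i},\qquad i=1,\dots,d.$$
Then $h-\id$ is continuous and periodic.

For each unit vector $w$, some $A^q_{\xi^i}w$ lies in the interior of $\pm\cC$. By compactness, this holds with $q$ bounded and with a uniform margin. So if the $\cU_i$ are small, any $x\ne y$ in $\RR^d$ satisfy $f^q_{\omega^i}y-f^q_{\omega^i}x\in\pm\cC$ for some $i$ and $q$. Then $\varphi_{\omega^i}(x)\ne\varphi_{\omega^i}(y)$. Thus $h$ is injective, and it defines a homeomorphism of $\TT^d$.

\medskip
\noindent\emph{Step 3: equality makes $h$ a conjugacy.}
As $\omega$ ranges over any nonempty open subset of $\Omega$, the lines $L^u_\omega$ span $\RR^d$. By Baire's theorem, for a dense set of $\omega$ no nonzero integer covector annihilates $L^u_\omega$, so that this line is dense in $\TT^d$. Fix such an $\omega$. Since $\supp\hat\mu$ projects onto $\Omega$, it contains a point $z=(\omega,x)$. Let $\gamma(t)$ be the positively oriented parametrization of the leaf of $z$ in $\RR^d$ by $\rho_z$-length, with $\gamma(0)=x$.

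Changing the future of $\omega$ keeps $z$ in $\supp\hat\mu$, and changes neither the leaf nor $\rho_z$. So if equality holds, Lemma \ref{lem:jensen} shows that $\varphi_{\omega'}\circ\gamma$ is affine for \emph{every} $\omega'\in\Omega$. In particular $t$ ranges over $\RR$, and
$$h(\gamma(t))=h(x)+tv$$
for some $v\ne0$. For fixed $q$, the vectors $A^{-q}_\omega(\gamma(t)-x)$, $t>0$, stay within bounded distance of $\cC$. Hence $A^{-q}_\omega v\in\cC$ for all $q$, which means that $v\in L^u_\omega$. Since $h$ is a homeomorphism, $\gamma$ is dense in $\TT^d$.

The periodic function $\varphi_{\omega'}-n_{\omega'}\circ h$ is bounded and affine along $\gamma$. It is therefore constant on $\gamma$, and so on $\TT^d$. By \eqref{eq:phi}, $n_{\omega'}\circ(h\circ f-A_f\circ h)$ is then constant for all $\omega'\in\Omega$ and $f\in\cK$. Thus $h\circ f\circ h^{-1}=A_f+v_f$.

\medskip
\noindent\emph{Step 4: regularity.}
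On the leaf of $z$, the density of $\rho_z$ is proportional to $\kappa(\omega,\cdot)$. It is thus bounded above and below, and uniformly $C^{r-1}$. So $\gamma$ is uniformly $C^r$, with speed bounded below. By density and the Arzel\`a--Ascoli theorem, $h^{-1}$ is uniformly $C^{r-}$ along all lines parallel to $v$. Its derivative in that direction is nonzero and lies in $E^u_\omega$.

Apply this to $d$ such words $\omega$, close to $\omega^1,\dots,\omega^d$ respectively. A function that is uniformly $C^{r-}$ along $d$ independent linear directions is $C^{r-}$, by repeated use of Journ\'e's lemma \cite{J}. The $d$ directional derivatives of $h^{-1}$ are independent at every point. Hence $h\in\diff^{r-}(\TT^d)$.
\end{proof}

\end{document}
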